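\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\bt}{b^{(2)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The conjectures of Singer and Wall for RFRS groups]{Leading terms and the conjectures of Singer and Wall for RFRS groups in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Singer Conjecture for closed aspherical 4-manifolds with virtually RFRS fundamental group, and Wall's Conjecture for virtually RFRS Poincar\'e duality groups of dimension three. Both follow from the fact that a virtually RFRS group $G$ of type $FP_2$ with $H^1(G;\Q G)=H^2(G;\Q G)=0$ has vanishing first $L^2$-Betti number. The proof reads an HNN decomposition of $G$ as a passage to leading terms. We also show that all finitely generated subgroups of a three-dimensional Poincar\'e duality group are of type $FP$, provided its integral group ring embeds in a skew field. As an application, we determine up to finite covers and homotopy the 4-manifolds above that have Euler characteristic zero.
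\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed aspherical manifold of dimension $n$. The \emph{Singer Conjecture} predicts that the $L^2$-Betti numbers $\bt_i(M)$ vanish unless $2i=n$. It implies the Hopf Conjecture on the sign of $\chi(M)$; see \cite[Chapter 11]{Luck}. The group $\pi_1(M)$ is a Poincar\'e duality group of dimension $n$, or \emph{$PD_n$-group}. \emph{Wall's Conjecture} in dimension three asserts that, conversely, every $PD_3$-group is the fundamental group of a closed aspherical 3-manifold \cite{Wall}. We study these problems for the following class of groups, introduced by Agol \cite{Agol08}.

\begin{definition}[RFRS group]
A group $G$ is \emph{RFRS} if it has a chain $G=G_0\geqslant G_1\geqslant\cdots$ of finite-index normal subgroups with trivial intersection such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$ for every $i$.
\end{definition}

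Virtually special groups are virtually RFRS. So are all subgroups of finitely generated right-angled Artin groups and Coxeter groups, and all cubulated hyperbolic groups \cite{Agol08,Agol13,HW}. Kielak \cite{Kielak} proved that an infinite finitely generated RFRS group virtually maps onto $\Z$ with finitely generated kernel exactly when its first $L^2$-Betti number is zero. To apply this to duality groups one has to know that number. Two questions arise:
\begin{itemize}
\item Does Poincar\'e duality in dimension at least three force the first $L^2$-Betti number of an RFRS group to vanish?
\item Is every RFRS $PD_3$-group a 3-manifold group?
\end{itemize}
We answer both affirmatively. For the first, much less than duality is needed.

\begin{theorem}\label{T:main}
Let $G$ be an infinite virtually RFRS group of type $FP_2$ such that $H^1(G;\Q G)=H^2(G;\Q G)=0$. Then $\bt_1(G)=0$, and a finite-index subgroup of $G$ maps onto $\Z$ with finitely generated kernel.
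\end{theorem}

In dimension four, the first $L^2$-Betti number is the only obstruction to the Singer Conjecture.

\begin{theorem}\label{T:singer}
Let $M$ be a closed aspherical manifold of dimension $n\geqslant3$ with virtually RFRS fundamental group. Then $\bt_1(M)=\bt_{n-1}(M)=0$. If $n=4$, then $M$ satisfies the Singer Conjecture and $\chi(M)\geqslant0$. If in addition $M$ is oriented, then $\chi(M)\geqslant|\operatorname{sign}(M)|$.
\end{theorem}

Our second main result answers the second question.

\begin{theorem}\label{T:wall}
Every virtually RFRS $PD_3$-group is the fundamental group of a closed aspherical 3-manifold.
\end{theorem}

For example, every $PD_3$-subgroup of a Coxeter group is a 3-manifold group. The two theorems combine to give a virtual fibering theorem in dimension four.

\begin{theorem}\label{T:euler}
Let $M$ be a closed aspherical 4-manifold with virtually RFRS fundamental group. Then $\chi(M)=0$ if and only if some finite cover of $M$ is homotopy equivalent to the mapping torus of a homeomorphism of a closed 3-manifold. If $\pi_1(M)$ is hyperbolic and cubulated, then $\chi(M)>0$.
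\end{theorem}

We do not know how to remove the RFRS hypothesis, and the general conjectures are not settled here. One step in the proof of Theorem \ref{T:wall}, however, holds much more widely. It is a homological form of Scott's core theorem.

\begin{theorem}\label{T:coherent}
Let $H$ be a finitely generated subgroup of a $PD_3$-group. If $\Z H$ embeds in a skew field, then $H$ is of type $FP$.
\end{theorem}

This covers all locally indicable $PD_3$-groups, and it shows that they contain closed surface subgroups (Corollary \ref{C:surface}).

\subsection{Motivations}

\subsubsection{The Singer Conjecture in low dimensions}
For 3-manifolds the conjecture follows from the work of Lott and L\"uck \cite{LL} and geometrization. In dimension four, Davis and Okun \cite{DO} proved it for right-angled Coxeter groups, and Okun and Schreve \cite{OS} for manifolds with suitable hierarchies, including Haken 4-manifolds. These proofs cut the manifold along aspherical hypersurfaces. Theorem \ref{T:singer} requires no such hypersurfaces, since its hypothesis concerns only the group.

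\subsubsection{Poincar\'e duality groups}
Every $PD_2$-group is a surface group \cite{EM,EL}. In dimension three, Wall's Conjecture is known for groups with an infinite cyclic normal subgroup \cite{Bowditch} and for cubulated hyperbolic groups \cite{Markovic,Haissinsky}. For RFRS groups, a virtual version follows from \cite{Kielak} and \cite{HK} if one \emph{assumes} that $\bt_1=0$. The fibering theorem of Fisher, Italiano and Kielak \cite{FIK} likewise takes $L^2$-acyclicity as a hypothesis. Kapovich and Kleiner \cite{KK} developed a theory of cores for those subgroups of $PD_3$-groups that are assumed to be of type $FP_2$. Theorems \ref{T:main} and \ref{T:coherent} supply these missing hypotheses.

\subsubsection{Decompositions and leading terms}
Our use of leading terms parallels Duan's decomposition formula \cite[Theorem 1.3]{Duan}. Its proof shows that cutting a 3-manifold along a surface dual to $\phi$ replaces the boundary operators by their $\phi$-leading terms. Combined with finite covers, this detects fibering over Linnell's skew field. A duality group offers no surface to cut along, but it has an HNN decomposition dual to $\phi$. The restriction map from the base group to an edge group is then the leading term of the Mayer--Vietoris map. This leading term need not be injective. We show that, nevertheless, no element of its kernel extends to a Novikov cocycle.

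Several other works are close in spirit. Mihalik and Shepherd \cite{MS} relate $H^2(G;\Z G)$ to the ends of the edge groups in splittings of $G$. Fisher and Linton \cite{FL} study the second Novikov cohomology of HNN extensions. Fisher, Linton and S\'anchez-Peralta \cite{FLS} show that coherent two-dimensional RFRS groups have $\bt_2=0$. The use of dimension over a skew field to obtain type $FP_2$ comes from Jaikin-Zapirain and Linton \cite{JL}, who treat two-dimensional groups with $\bt_2=0$.

\subsection{Proof ingredients}

\subsubsection{Algebraic preliminaries}
Section \ref{S:prelim} recalls Linnell's skew field, the Novikov ring and Kielak's theorems.

\subsubsection{Leading terms and HNN decompositions}
In Section \ref{S:hnn} we show that the first Novikov cohomology vanishes for every epimorphism onto $\Z$. The hypotheses of Theorem \ref{T:main} make the Mayer--Vietoris map invertible, and Grushko's theorem bounds how far its inverse can lower degrees. Theorem \ref{T:main} follows by passing to a finite cover in which a maximal minor becomes invertible over the Novikov ring.

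\subsubsection{Finitely generated subgroups of $PD_3$-groups}
Section \ref{S:coherent} proves Theorem \ref{T:coherent}. A dimension count over the skew field shows that cycles far from $H$ do not link cycles in $H$. An accessibility argument then bounds the region needed to fill the cycles in $H$.

\subsubsection{Applications}
Section \ref{S:app} deduces Theorems \ref{T:singer}, \ref{T:wall} and \ref{T:euler}.

\section{Algebraic preliminaries}\label{S:prelim}

Modules are left modules unless stated otherwise. Finiteness properties and Poincar\'e duality are taken over $\Z$. A \emph{$PD_n$-group} is a group $G$ of type $FP$ such that $H^i(G;\Z G)$ is infinite cyclic for $i=n$ and zero otherwise. It is \emph{orientable} if $G$ acts trivially on $H^n(G;\Z G)$. Such groups are torsion-free, and they are one-ended for $n\geqslant2$.

\subsection{Linnell's skew field}
Subgroups of RFRS groups are RFRS, and a nontrivial finitely generated RFRS group maps onto $\Z$. Hence RFRS groups are locally indicable, and in particular torsion-free.

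Let $G$ be locally indicable. By \cite{JLA} it satisfies the Atiyah Conjecture. Thus the division closure $\D_G$ of $\Q G$ in the algebra of affiliated operators is a skew field, and the rank $\rk D$ over $\D_G$ of a matrix $D$ over $\Q G$ is its von Neumann rank \cite[Chapter 10]{Luck}.

Suppose that $G'\leqslant G$ has finite index $d$. A choice of coset representatives turns $D$ into a matrix $D'$ over $\Q G'$, in which each entry of $D$ is replaced by a $d\times d$ block. We have
\begin{equation}\label{E:restriction}
\rk D'=d\cdot\rk D .
\end{equation}

\subsection{The Novikov ring and leading terms}
Let $\phi\colon G\to\Z$ be an epimorphism with kernel $N$, and choose $t\in G$ with $\phi(t)=1$. The ring $R=\Q G$ is graded by the subspaces $R_k=\Q[\phi^{-1}(k)]$. The \emph{Novikov ring} is
\[
\Lambda_\phi=\Big\{\sum_{k\geqslant k_0}a_k\ \Big|\ k_0\in\Z,\ a_k\in R_k\Big\}.
\]
The \emph{leading term} of a nonzero series is its nonzero term of lowest degree.

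If $G$ is locally indicable, then $\D_G$ is the field of fractions of the twisted Laurent polynomial ring $\D_N[t^{\pm1}]$ \cite[Lemma 10.69]{Luck}. Therefore the skew field $\D_N(\!(t)\!)$ of twisted Laurent series contains both $\D_G$ and $\Lambda_\phi$, compatibly with the inclusions of $\Q G$. On $\D_G$, taking the leading term of the series is the leading term map $L_\phi$ of \cite{Duan}. Ranks of matrices over $\Q G$ can be computed in $\D_N(\!(t)\!)$.

\subsection{Kielak's theorems}

\begin{theorem}[{\cite[Theorems 5.2 and 5.3]{Kielak}}]\label{T:kielak}
Let $G$ be a nontrivial finitely generated RFRS group.
\begin{enumerate}[\rm(1)]
\item Let $X$ be a square matrix over $\Q G$ that is invertible over $\D_G$. Then there are a finite-index subgroup $G'$ and an epimorphism $\phi\colon G'\to\Z$ such that the restricted matrix $X'$ is invertible over $\Lambda_\phi$.
\item If $\bt_1(G)=0$, then a finite-index subgroup of $G$ maps onto $\Z$ with finitely generated kernel.
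\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 5.2]{Kielak} for the two-term complex with differential $X$. That theorem gives a nonempty open set of suitable classes in $H^1(G';\R)$. We choose a nonzero rational class in this set and rescale it.

\section{Leading terms and HNN decompositions}\label{S:hnn}

In this section $\phi\colon G\to\Z$ is an epimorphism from a torsion-free group. We write $R=\Q G$ and $\Lambda=\Lambda_\phi$.

\subsection{Cohomology of the pieces}

\begin{lemma}\label{L:pieces}
Let $A\leqslant\ker\phi$ be finitely generated.
\begin{enumerate}[\rm(1)]
\item $H^1(A;R)=\bigoplus_kH^1(A;R_k)$ is a graded right $R$-module, and $H^1(A;\Lambda)$ is the group of series $\sum_{k\geqslant k_0}u_k$ with $u_k\in H^1(A;R_k)$.
\item The right $R$-module $H^1(A;R)$ is finitely generated.
\item If $A$ is nontrivial, then $H^0(A;\Lambda)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
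Each $R_k$ is an $A$-submodule, and a derivation is determined by its values on a finite generating set. So a derivation $A\to R$ is a finite sum of derivations $A\to R_k$, and a derivation $A\to\Lambda$ is a series of them with degrees bounded below. It is inner if and only if all its components are inner. This proves (1).

By the theorems of Grushko and Stallings, $A$ is the fundamental group of a finite graph of groups with trivial edge groups, whose vertex groups $A_v$ are finitely generated and either trivial or one-ended. Since $R$ is a free $\Q A_v$-module, $H^1(A_v;R)=0$. The Mayer--Vietoris sequence then gives a surjection of right $R$-modules $R^e\to H^1(A;R)$, where $e$ is the number of edges. This proves (2).

For (3), the group $A$ is infinite, and each homogeneous term of an invariant series is an invariant element with finite support.
\end{proof}

\subsection{The decomposition sequence}
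Assume that $G$ is of type $FP_2$. By Bieri and Strebel \cite[Theorem A]{BS}, it is an HNN extension with stable letter $t$, $\phi(t)=1$, whose base group $A\leqslant\ker\phi$ and associated subgroups $C,\ t^{-1}Ct\leqslant A$ are finitely generated. For every $G$-module $V$ there is an exact Mayer--Vietoris sequence
\begin{equation}\label{E:MV}
H^0(C;V)\to H^1(G;V)\to H^1(A;V)\xrightarrow{\ \alpha_0-\alpha_1\ }H^1(C;V)\to H^2(G;V).
\end{equation}
On a derivation $u\colon A\to V$ the two maps are given by
\[
(\alpha_0u)(c)=u(c),\qquad(\alpha_1u)(c)=t\cdot u(t^{-1}ct).
\]
For $V=R$ both are right $R$-linear. The map $\alpha_0$ preserves degrees, and $\alpha_1$ raises them by one. Thus $\alpha_0$ is the leading term of $\alpha=\alpha_0-\alpha_1$. For $V=\Lambda$ the maps act term by term on the series of Lemma \ref{L:pieces}(1).

\begin{proposition}\label{P:novikov}
Let $G$ be a torsion-free group of type $FP_2$ such that $H^1(G;\Q G)=H^2(G;\Q G)=0$. Then $H^1(G;\Lambda_\phi)=0$ for every epimorphism $\phi\colon G\to\Z$.
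\end{proposition}
\begin{proof}
Put $U=H^1(A;R)$ and $W=H^1(C;R)$. By \eqref{E:MV} with $V=R$, the map $\alpha\colon U\to W$ is an isomorphism of right $R$-modules.

By Lemma \ref{L:pieces}, $W$ is generated by finitely many homogeneous elements $w_j$, say of degrees $e_j$. Choose $m\geqslant0$ such that each $\alpha^{-1}(w_j)$ has all its components in degrees at least $e_j-m$. Every element of $W_k$ is a sum $\sum_jw_jr_j$ with $r_j\in R_{k-e_j}$. Hence
\begin{equation}\label{E:bounded}
\alpha^{-1}(W_k)\subset\bigoplus_{i\geqslant k-m}U_i\qquad\text{for all }k\in\Z.
\end{equation}

The group $C$ is nontrivial. Otherwise $G=A*\Z$ would have more than one end, contrary to $H^1(G;\Q G)=0$. So $H^0(C;\Lambda)=0$, and \eqref{E:MV} identifies $H^1(G;\Lambda)$ with the kernel of $\alpha$ on $H^1(A;\Lambda)$.

Suppose that $u=\sum_{k\geqslant k_0}u_k$ lies in this kernel and has leading term $u_{k_0}\neq0$. Comparing degrees gives $\alpha_0u_{k_0}=0$ and $\alpha_0u_{k+1}=\alpha_1u_k$ for $k\geqslant k_0$. Take $n=k_0+m$. The truncation $u_{k_0}+\cdots+u_n$ is an element of $U$, and
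\[
\alpha(u_{k_0}+\cdots+u_n)=-\alpha_1u_n\in W_{n+1}.
\]
By \eqref{E:bounded}, all components of this truncation have degree at least $n+1-m=k_0+1$. This contradicts $u_{k_0}\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Proposition \ref{P:novikov} does not by itself determine $\bt_1(G)$, because a cocycle over the skew field need not have a nonzero multiple with coefficients in $\Lambda_\phi$. Finite covers remove this difficulty.

\begin{proof}[Proof of Theorem \ref{T:main}]
The hypotheses pass to finite-index subgroups, by Shapiro's lemma, and $\bt_1$ is multiplied by the index. So we may assume that $G$ is RFRS. Choose an exact sequence
\[
\Q G^{n_2}\xrightarrow{D_2}\Q G^{n_1}\xrightarrow{D_1}\Q G^{n_0}\to\Q\to0,
\]
where the matrices act on row vectors from the right. Then
\[
\bt_1(G)=n_1-\rk D_1-\rk D_2 .
\]
Let $r=\rk D_2$. After permuting the bases, we can write
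\[
D_2=\begin{pmatrix}X&Y\\ Z&T\end{pmatrix},
\]
where $X$ is an $r\times r$ matrix that is invertible over $\D_G$. Let $G'$ and $\phi$ be given by Theorem \ref{T:kielak}(1). Put $d=[G:G']$ and $\Lambda=\Lambda_\phi$, and let $\mathcal L$ be the Laurent series skew field containing $\Lambda$ and $\D_{G'}$.

The group $H^1(G';\Lambda)$ is the middle cohomology of the complex of column vectors
\[
\Lambda^{dn_0}\xrightarrow{D_1'}\Lambda^{dn_1}\xrightarrow{D_2'}\Lambda^{dn_2}.
\]
Since $X'$ is invertible over $\Lambda$, the matrix
\[
K=\begin{pmatrix}-(X')^{-1}Y'\\ I\end{pmatrix}
\]
has entries in $\Lambda$. Its rank over $\mathcal L$ is $d(n_1-r)$. By \eqref{E:restriction}, the rank of $D_2'$ over $\mathcal L$ is $dr$, which is the size of $X'$. So the Schur complement $T'-Z'(X')^{-1}Y'$ is zero, and $D_2'K=0$.

Proposition \ref{P:novikov} applies to $G'$, so every column of $K$ is a coboundary. Thus $K=D_1'J$ for some matrix $J$ over $\Lambda$. Taking ranks over $\mathcal L$ gives
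\[
d(n_1-r)\leqslant\rk D_1'=d\cdot\rk D_1 .
\]
Hence $\bt_1(G)=0$. The last assertion is Theorem \ref{T:kielak}(2).
\end{proof}

\begin{remark}
Closed hyperbolic surfaces show that the hypothesis on $H^2(G;\Q G)$ cannot be dropped. The statement also has no direct analogue in degree two. A product of two such surfaces has $H^i(G;\Q G)=0$ for $i\leqslant3$, but $\bt_2(G)>0$.
\end{remark}

\section{Finitely generated subgroups of $PD_3$-groups}\label{S:coherent}

We now prove Theorem \ref{T:coherent}. Finite-index subgroups of a $PD_3$-group are of type $FP$, and infinite-index subgroups have cohomological dimension at most two \cite{Strebel}. It therefore suffices to show that $H$ is of type $FP_2$. This property passes to finite-index overgroups and to finite free products. By the theorems of Grushko and Stallings, we may assume that the ambient $PD_3$-group $G$ is orientable and that $H$ is one-ended. Fix a skew field $\mathcal F\supset\Z H$.

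\subsection{Duality with bounded supports}
This setup follows the coarse Alexander duality of \cite{KK}. Let $\Gamma$ be the Cayley graph of $G$ for a finite generating set that contains generators of $H$. Extend the cellular chain complex $B_1\to B_0$ of $\Gamma$ to a resolution $B_*$ of $\Z$ by finitely generated based free $\Z G$-modules. The translates $g\sigma$ of the basis elements are called \emph{cells}, and $g\sigma$ is \emph{located} at $g$. In particular, an edge is located at its initial vertex. Let $B^*$ be the complex of finitely supported integral cochains.

The group $G$ has a finitely generated projective resolution of length three whose dual is again a projective resolution of $\Z$. Hence $B^*$ is exact in degree two, and there are $G$-maps
\[
\Phi\colon B_i\to B^{3-i},\qquad\Psi\colon B^{3-i}\to B_i,\qquad\Theta\colon B_i\to B_{i+1}
\]
such that $\Phi\partial=\delta\Phi$, $\Psi\delta=\partial\Psi$ and $1-\Psi\Phi=\partial\Theta+\Theta\partial$. Fix an integer $\kappa\geqslant1$ such that, in degrees at most three, each of $\partial,\Phi,\Psi,\Theta$ moves supports by at most $\kappa$.

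For every 1-cycle $c$ there is $w\in B^1$ with $\delta w=\Phi c$. We say that $w$ \emph{spans} $c$. For every $f\in B^0$ we then have
\begin{equation}\label{E:fill}
c=\partial\big(\Psi(w-\delta f)+\Theta c\big).
\end{equation}

The \emph{height} of a cell is the distance from its location to $H$. In each dimension there are finitely many $H$-orbits of cells of a given height. Let $\Gamma_{\leqslant r}$ and $\Gamma_{>r}$ be the subgraphs spanned by the vertices of height at most $r$ and greater than $r$. The graph $\Gamma_{\leqslant r}$ is connected, and $H$ acts on it freely and cocompactly. So it is one-ended. The graph $\Gamma_{\leqslant0}$ is a Cayley graph of $H$.

\subsection{Cycles far from the subgroup}
The next lemma is the only place where $\mathcal F$ is used.

\begin{lemma}\label{L:far}
There is $r$ such that every 1-cycle of $\Gamma_{>r}$ bounds a 2-chain whose cells all have height greater than $\kappa$.
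\end{lemma}
\begin{proof}
Put $s=2\kappa+1$. The module $C_1(\Gamma_{\leqslant s})$ is finitely generated and free over $\Z H$. So the span of all cycles in the finite-dimensional space $\mathcal F\otimes_{\Z H}C_1(\Gamma_{\leqslant s})$ is already spanned by finitely many cycles $c_1,\dots,c_m$.

A cochain $v\in B^1$ defines a $\Z H$-linear map
\[
\hat v\colon C_1(\Gamma_{\leqslant s})\to\Z H\subset\mathcal F,\qquad\hat v(c)=\sum_{h\in H}v(h^{-1}c)\,h,
\]
and this map extends $\mathcal F$-linearly. Consequently, if $v$ vanishes on all $H$-translates of $c_1,\dots,c_m$, then it vanishes on every cycle of $\Gamma_{\leqslant s}$.

Write $c_i=\partial b_i$, and choose $r\geqslant s$ such that all cells of all $b_i$ have height at most $r-\kappa$. Let $\gamma$ be a cycle of $\Gamma_{>r}$, and let $v$ span it. Then $\delta v=\Phi\gamma$ is supported at heights greater than $r-\kappa$. So $v(hc_i)=\delta v(hb_i)=0$ for all $h\in H$ and all $i$.

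It follows that the restriction of $v$ to $\Gamma_{\leqslant s}$ is the coboundary of a function $f$ on its vertices. This graph is one-ended and $v$ is finitely supported, so $f$ is constant outside a finite set. Subtract that constant and extend by zero, so that $f\in B^0$. Now $v-\delta f$ vanishes on $\Gamma_{\leqslant s}$, and is therefore supported at heights at least $s$. The 2-chain that \eqref{E:fill} provides for $\gamma$ has all its cells at height at least $s-\kappa>\kappa$.
\end{proof}

\subsection{Cuts far from the subgroup}
A \emph{cut} of a graph is a set $E$ of vertices such that only finitely many edges join $E$ to its complement. We write $\delta E$ for this set of edges. Two cuts are \emph{almost equal} if their symmetric difference is finite. A family of cuts is \emph{nested} if for any two members $E,E'$, one of $E,E^c$ is disjoint from one of $E',E'^c$.

We use the theorem of Dicks and Dunwoody \cite[Theorem II.2.20]{DD}: if a group acts on a connected graph, then the Boolean algebra of cuts is generated by an invariant nested family. The proof below is an accessibility argument of the usual kind.

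\begin{lemma}\label{L:cuts}
For every $r\geqslant0$ there is $r'\geqslant r$ with the following property. If $f$ is an integer-valued function on the vertices of $\Gamma_{>r}$ whose coboundary in $\Gamma_{>r}$ is finitely supported, then there is $f_0\in B^0$ with $\delta f_0=\delta f$ on $\Gamma_{>r'}$.
\end{lemma}
\begin{proof}
Every component of $\Gamma_{>r}$ contains a vertex of height $r+1$, so there are finitely many $H$-orbits of components. The support of $\delta f$ meets only finitely many components. It is thus enough to treat a single component $Y$.

Let $K\leqslant H$ be the stabilizer of $Y$, and let $Z$ be the set of vertices of $Y$ of height $r+1$. Then $K$ acts freely on $Z$ with finitely many orbits. Every edge of $\Gamma$ leaving $Y$ has an endpoint in $Z$. We note that
\begin{equation}\label{E:finite}
\text{a cut $E$ of $Y$ is finite whenever $E\cap Z$ is finite.}
\end{equation}
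Indeed, such a set is a cut of the one-ended graph $\Gamma$, and its complement contains $H$.

\medskip\noindent\emph{Step 1: $K$ is finitely generated.}
We use an argument of Tim\'ar \cite{Timar}. Suppose that $Z=Z_1\sqcup Z_2$, where the two parts are nonempty and at distance greater than $2\kappa+2$ in $\Gamma$. Let $u$ be the 1-cochain that agrees with $\delta1_Y$ on the edges meeting $Z_1$ and is zero elsewhere. On the boundary of any 2-cell, $u$ agrees with $\delta1_Y$ or with zero. Hence $u$ vanishes on all cycles.

On the other hand, there is a loop that enters $Y$ at $Z_1$, runs inside $Y$ to $Z_2$, and returns through $\Gamma_{\leqslant r}$. The value of $u$ on it is $\pm1$, a contradiction. So joining points of $Z$ at distance at most $2\kappa+2$ gives a connected locally finite graph. The group $K$ acts on it freely and cocompactly, and is therefore generated by finitely many, say $\rho$, elements.

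\medskip\noindent\emph{Step 2: finitely many cuts suffice.}
Take a $K$-invariant nested generating family for the cuts of $Y$, closed under complements. Let $\mathcal E$ consist of its members $E$ for which both $E$ and $E^c$ are infinite. We claim that $\mathcal E$ has at most $3\rho$ members up to translation, complementation and almost equality.

It suffices to prove this for a nonempty subfamily $\mathcal E_0$ that consists of finitely many orbits and is closed under complements. Each edge of $Y$ lies in $\delta E$ for only finitely many $E\in\mathcal E_0$. Hence $\mathcal E_0$ is the set of oriented edges of a $K$-tree $\mathcal T$, and there is an equivariant map $\nu$ from the vertices of $Y$ to those of $\mathcal T$ such that the members of $\mathcal E_0$ are the preimages of the half-trees \cite[Section II.1]{DD}. The setwise stabilizer of an edge of $\mathcal T$ preserves a nonempty finite set $\delta E$. It is thus finite, and so trivial.

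The action on $\mathcal T$ is minimal. Otherwise, take an edge outside a nonempty invariant subtree, and let $E$ correspond to the half-tree not containing that subtree. The translates of $E$ are pairwise disjoint, so $E$ contains at most one point of each $K$-orbit. By \eqref{E:finite}, $E$ is finite, a contradiction.

Next, let $x$ be a vertex of $\mathcal T$ of valence two with trivial stabilizer. The cut $\nu^{-1}(x)$ contains at most one point of each $K$-orbit, so it is finite by \eqref{E:finite}. The two edges at $x$, suitably oriented, therefore give almost equal cuts.

Erase the images of all such vertices from the finite graph $K\backslash\mathcal T$, merging the adjacent edges. If what remains is a circle without vertices, the claim holds. Otherwise let it have $e$ edges, first Betti number $\beta$, $p$ vertices with nontrivial group and $q$ vertices with trivial group. By minimality the last kind have valence at least three. Thus $2e\geqslant p+3q$ and $e=p+q+\beta-1$, which gives $e\leqslant2p+3\beta-3$. Grushko's theorem gives $p+\beta\leqslant\rho$. Hence $e\leqslant3\rho$, as claimed.

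\medskip\noindent\emph{Step 3: conclusion.}
Let $E_1,\dots,E_l$ represent the classes in Step 2. Choose $r'\geqslant r$ at least as large as the heights of the endpoints of all edges in $\delta E_1\cup\dots\cup\delta E_l$. The function $f|_Y$ takes finitely many values, and its level sets are cuts. Each level set is almost equal to a Boolean combination of $K$-translates of the $E_j$. The coboundary of such a combination contains no edge of $\Gamma_{>r'}$. So $f|_Y$ is the sum of a finitely supported function $f_0$ and a function whose coboundary vanishes on $Y\cap\Gamma_{>r'}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:coherent}}

\begin{proof}[Proof of Theorem \ref{T:coherent}]
Take $r$ from Lemma \ref{L:far} and $r'$ from Lemma \ref{L:cuts}. Let $c$ be any cycle of $\Gamma_{\leqslant0}$, and let $w$ span it. Then $\delta w=\Phi c$ is supported at heights at most $\kappa$. By Lemma \ref{L:far}, $w$ vanishes on every cycle of $\Gamma_{>r}$, so it is a coboundary on that graph.

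By Lemma \ref{L:cuts}, there is $f_0\in B^0$ such that $w-\delta f_0$ vanishes on $\Gamma_{>r'}$. This cochain is supported at heights at most $r'+1$. Formula \eqref{E:fill} now shows that $c$ bounds a 2-chain whose cells have height at most $r'+1+\kappa$. This bound does not depend on $c$.

Since $H$ acts freely on $\Gamma$, there is an $H$-equivariant chain retraction $\pi$ from the chains of $\Gamma$ onto those of $\Gamma_{\leqslant0}$. We conclude that the cycle module of $\Gamma_{\leqslant0}$ is spanned by the cycles $\pi\partial\sigma$, where $\sigma$ ranges over the 2-cells of height at most $r'+1+\kappa$. These form finitely many $H$-orbits. Thus $H$ is of type $FP_2$.
\end{proof}

\begin{corollary}\label{C:surface}
Let $G$ be a $PD_3$-group such that $\Z G$ embeds in a skew field and some finite-index subgroup maps onto $\Z$. Then $G$ contains the fundamental group of a closed aspherical surface. In particular, this holds for every locally indicable $PD_3$-group.
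\end{corollary}
\begin{proof}
By \cite{BS}, a finite-index subgroup is an HNN extension of a finitely generated group $A$ of infinite index. This group is not free, since an HNN extension of a free group has cohomological dimension at most two. It is of type $FP_2$ by Theorem \ref{T:coherent}. By \cite[Corollary 1.3]{KK}, an infinite-index subgroup of type $FP_2$ of a $PD_3$-group is free or contains a closed surface group. For locally indicable $G$ we have $\Z G\subset\D_G$.
\end{proof}

\section{Applications}\label{S:app}

Every $PD_n$-group with $n\geqslant3$ is of type $FP_2$ and has $H^1(G;\Q G)=H^2(G;\Q G)=0$. So Theorem \ref{T:main} applies whenever such a group is virtually RFRS.

\subsection{The Singer Conjecture}

\begin{proof}[Proof of Theorem \ref{T:singer}]
Theorem \ref{T:main} gives $\bt_1(M)=0$, and $\bt_0(M)=0$ because $\pi_1(M)$ is infinite. Poincar\'e duality gives $\bt_{n-1}(M)=\bt_n(M)=0$. For $n=4$ this is the Singer Conjecture, and $\chi(M)=\bt_2(M)\geqslant0$.

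Now let $M$ be an oriented 4-manifold. Take a cover of finite degree $d$ whose fundamental group maps onto $\Z$ with kernel generated by $m$ elements. Its $k$-fold cyclic cover $M_k$ has $b_1(M_k)\leqslant m+1$. The signature and the Euler characteristic are multiplicative under finite covers, so
\[
dk\,|\operatorname{sign}(M)|\leqslant b_2(M_k)=dk\,\chi(M)-2+2b_1(M_k)\leqslant dk\,\chi(M)+2m .
\]
Divide by $dk$ and let $k\to\infty$.
\end{proof}

\subsection{Wall's Conjecture}

\begin{proposition}\label{P:bundle}
A virtually RFRS $PD_3$-group has a finite-index characteristic subgroup that is the fundamental group of a closed orientable aspherical surface bundle over the circle.
\end{proposition}
\begin{proof}
By Theorem \ref{T:main}, there is an RFRS subgroup of finite index of the form $G'=N\rtimes\Z$ with $N$ finitely generated. Since $\Z N\subset\D_N$, Theorem \ref{T:coherent} shows that $N$ is of type $FP$. (This step also follows from \cite{HK}.) The Lyndon--Hochschild--Serre spectral sequence then gives $H^i(N;\Z N)\cong H^{i+1}(G';\Z G')$. So $N$ is a $PD_2$-group, and hence the fundamental group of a closed aspherical surface \cite{EM,EL}.

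By the Dehn--Nielsen theorem, $G'$ is the fundamental group of a surface bundle over the circle. Finite covers of such bundles are again such bundles. Finally, every finite-index subgroup of a finitely generated group contains a characteristic subgroup of finite index.
\end{proof}

The passage from a finite-index subgroup to the whole group is standard.

\begin{proof}[Proof of Theorem \ref{T:wall}]
Let $G_0=\pi_1(Y)$ be the subgroup of $G$ given by Proposition \ref{P:bundle}. The manifold $Y$ is Haken.

Suppose first that $Y$ is Seifert fibered. After shrinking $G_0$ to a smaller normal subgroup of finite index, $Y$ is an orientable circle bundle over an orientable surface. Then either $G_0\cong\Z^3$ or the center of $G_0$ is infinite cyclic. In the first case, $G$ is the group of a closed flat manifold by Bieberbach's theorem. In the second case, $G$ has an infinite cyclic normal subgroup, and by \cite{Bowditch} it is the group of a closed Seifert manifold.

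Suppose now that $Y$ is not Seifert fibered. Then $G_0$ has trivial center. Its centralizer in $G$ is therefore finite, and hence trivial. So $G/G_0$ embeds in $\operatorname{Out}(G_0)$, and $G$ is its preimage in $\operatorname{Aut}(G_0)$.

By Zimmermann's theorem \cite[Satz 0.1]{Zimmermann}, every finite subgroup of $\operatorname{Out}(\pi_1(Y))$, for $Y$ closed, orientable, Haken and not Seifert fibered, is realized by an action on $Y$. Apply this to $G/G_0$. The group of all lifts of the action to $\widetilde Y$ is the same preimage, so it is isomorphic to $G$. It acts properly and cocompactly. It also acts freely, because $G$ is torsion-free. The quotient is the required manifold.
\end{proof}

\subsection{Four-manifolds with Euler characteristic zero}
We use the following theorem of Hillman and Kochloukova \cite{HK}. If $M$ is a closed aspherical 4-manifold with $\chi(M)=0$, and $N$ is a finitely generated normal subgroup of $\pi_1(M)$ with quotient $\Z$, then $N$ is a $PD_3$-group.

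\begin{proof}[Proof of Theorem \ref{T:euler}]
Mapping tori have Euler characteristic zero, which gives one direction.

Conversely, let $\chi(M)=0$. By Theorem \ref{T:main}, $\pi_1(M)$ has an RFRS subgroup of finite index of the form $N\rtimes\Z$ with $N$ finitely generated. By \cite{HK}, $N$ is a $PD_3$-group, and it is RFRS. Proposition \ref{P:bundle} provides a characteristic subgroup $N_0=\pi_1(Y)$ of finite index in $N$, where $Y$ is a closed orientable aspherical surface bundle. The group $N_0\rtimes\Z$ has finite index in $\pi_1(M)$.

By Waldhausen's theorem \cite{Waldhausen}, the monodromy automorphism of $N_0$ is induced by a homeomorphism of the Haken manifold $Y$. Its mapping torus is aspherical with fundamental group $N_0\rtimes\Z$. It is therefore homotopy equivalent to a finite cover of $M$.

Finally, we show that $N_0\rtimes\Z$ contains $\Z^2$. This is clear if $N_0$ does. If not, then $Y$ is hyperbolic by Thurston's theorem, and $\operatorname{Out}(N_0)$ is finite by Mostow rigidity. So $N_0\rtimes\Z$ contains $N_0\times\Z$, and hence $\Z^2$. Thus $\pi_1(M)$ is not hyperbolic when $\chi(M)=0$. Since cubulated hyperbolic groups are virtually RFRS, the last assertion follows from Theorem \ref{T:singer}.
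\end{proof}

\end{document}
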